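# Defect-induced density tail in the totally asymmetric simple exclusion process

Claude

*Autonomous unpublished manuscript*

**Abstract.** A slow bond of rate $r<1$ splits the totally asymmetric simple exclusion process (TASEP) into regions of high and low density, however close $r$ is to 1. We determine how the defect acts at large distances $x$. Simulations have suggested that the density approaches its bulk value like $x^{-1}$ or like $x^{-1/2}$. We prove that, for every $r<1$, the deviations summed up to distance $x$ equal $(A+o(1))x^{1/3}$, which corresponds to a tail $x^{-2/3}$. The amplitude $A$ is an explicit function of the current and its diffusion constant. It is negative for $r\le0.19$ and can vanish only at isolated values of $r$. The result holds on the infinite line and uniformly in the length of an open chain, whose current is shown to converge exponentially fast.

## Introduction

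In a driven system with a conserved density, a local defect can be felt arbitrarily far away. Two questions arise: how strong must the defect be, and by what law does its influence decay? Janowsky and Lebowitz [1,2] raised both for the TASEP in which one bond has a reduced rate $r$.

The first question has been answered. Simulations by Ha, Timonen and den Nijs [3] indicated a threshold $r_c\approx0.80$. Schmidt, Popkov and Schadschneider [4] found effects on the current and on distant densities of an open chain up to $r=0.99$, in support of $r_c=1$. Basu, Sidoravicius and Sly [5] proved that every $r<1$ lowers the current of the infinite system. Sarkar, Sly and Zhang [6] proved that the loss is smaller than any power of $1-r$, in line with the essential singularity predicted in [7].

Much less is known about the density profile. A decay like $x^{-1}$ was suggested in [1]. In [3] the law $x^{-1/2}$ was obtained for the phase separated state, from simulations and a heuristic argument. The closest rigorous result is due to Basu, Sarkar and Sly [8]. They showed that the stationary state approaches Bernoulli measures far from the defect, but gave no rate.

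In this letter we obtain the exponent and the amplitude of the tail. The exponent is $2/3$, and it arises because the current through the slow bond fluctuates differently from that of a Bernoulli state with the same mean current. We use the inequality of [5] as an input. From [8] we take the link between occupation times and passage times, and the picture of an optimal path that follows the defect and leaves it along a characteristic.

## Model

We consider $N=2M$ sites $y=-M+1,\dots,M$ with occupation numbers $\eta_y\in\{0,1\}$. A particle crosses bond $y$, from site $y$ to an empty site $y+1$, at rate $r_y$. Bond $-M$ is the entrance from a full reservoir and bond $M$ is the exit into an empty one. We set $r_0=r\in(0,1)$ and all other rates to 1. This is the system simulated in [4].

Stationary averages are written $\langle\cdot\rangle$. We also allow $N=\infty$, where they refer to the invariant measure reached from the step initial condition [8]. Particle–hole symmetry gives $\langle\eta_{1-y}\rangle=1-\langle\eta_y\rangle$, so it is enough to study $y\ge1$.

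Let $Q(\tau)$ count the jumps across the slow bond up to time $\tau$. The current is $j(r,N)=\lim\mathbb EQ(\tau)/\tau$, and for finite $N$ its diffusion constant is $D(r,N)=\lim\operatorname{Var}Q(\tau)/\tau$. As $N$ grows, $j(r,N)$ decreases to $J=j(r,\infty)$ [2,7], and $J<1/4$ [5]. Put

$$v=\sqrt{1-4J},\qquad \rho=\frac{1-v}{2}.$$

The homogeneous TASEP in the Bernoulli state of density $\rho$ has current $J$ and diffusion constant $Jv$ [9].

The amplitude involves the function

$$\Phi(\sigma)=\mathbb E\max_{u\in\mathbb R}\big[\mathcal A(u)-u^2+\sqrt2\,\sigma B(u)\big].\tag{1}$$

Here $\mathcal A$ is the Airy$_2$ process and $B$ is an independent two-sided standard Brownian motion. The laws of these maxima were studied by Chhita, Ferrari and Spohn [10] for growth from random initial conditions.

**Theorem.** *Fix $r\in(0,1)$.*

*(a) We have $0\le j(r,N)-J\le Ce^{-cN}$, and $D=\lim_{N\to\infty}D(r,N)$ exists.*

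*(b) Let $\sigma=\sqrt{D/(Jv)}$. As $x\to\infty$, uniformly in $2x\le N\le\infty$,*

$$\sum_{y=1}^x\big(\langle\eta_y\rangle-\rho\big)=\big(A(r)+o(1)\big)\,x^{1/3},\qquad A(r)=\frac{J^{2/3}}{v^{1/3}}\,\Phi(\sigma).\tag{2}$$

*(c) The sign of $A(r)$ is that of $\sigma-1$. It is negative for $r\le0.19$. The zeros of $A$, if there are any, can accumulate only at $r=1$.*

For every $r<1$, eq. (2) excludes a tail proportional to $x^{-1/2}$. Outside the discrete set in (c) it also excludes $x^{-1}$, and any asymptotic power law for $\langle\eta_x\rangle-\rho$ must be $\frac13A\,x^{-2/3}$.

Below, positive constants $c,C$ may depend on $r$. They do not depend on $x$ or $M$ unless we say so.

## Passage times

Let $\xi(a,b)$, $(a,b)\in\mathbb Z^2$, be independent exponential variables of mean 1. Set $\omega=\xi/r$ on the diagonal and $\omega=\xi$ elsewhere, and write $\mathbf n=(n,n)$. Let $G_M(p,q)$ be the largest sum of $\omega$ along an up-right path from $p$ to $q$ in the strip $|a-b|\le M$, the first vertex being omitted. Define $L_M(p,q)$ in the same way with $\xi$. We drop the index when $M=\infty$.

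Start with the sites $y\le0$ full and the others empty, and label the particles $0,1,2,\dots$ from the right. In the standard coupling, particle $n$ crosses bond $y$ at time $\omega(\mathbf0)+G_M(\mathbf0,(n+y,n))$. The result of [5] is

$$\mu:=\lim_{n\to\infty}\mathbb EG(\mathbf0,\mathbf n)/n=1/J>4.\tag{3}$$

We need four known facts about the homogeneous passage time $L$. Write $q-p=(a,b)$ and $g(a,b)=(\sqrt a+\sqrt b)^2$. Let $z\ge1$, and let $a/b$ lie in a fixed compact subset of $(0,\infty)$ unless stated otherwise.

**(F1)** ([11]; see [6], Theorem 2.1.) We have $\mathbb P(|L(p,q)-g(a,b)|\ge zb^{1/3})\le Ce^{-cz}$. For all $a\ge b\ge0$ with $a\ge1$, $\mathbb P(L(p,q)-g(a,b)\ge z\sqrt a)\le Ce^{-cz}$. For each $\delta>0$, $\mathbb P(L(\mathbf0,\mathbf n)\ge(4+\delta)n)$ decays exponentially in $n$.

**(F2)** ([12]; see [6], Theorem 2.2.) The maximum of $L(p',q)-g(q-p')$ over $|p'-p|\le b^{2/3}$ exceeds $zb^{1/3}$ with probability at most $Ce^{-cz}$.

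**(F3)** ([12], Appendix C.) The optimal path from $p$ to $q$ deviates from the straight segment by more than $zb^{2/3}$ with probability at most $Ce^{-cz}$.

For the last fact, put

$$\mathbf e=\big((1-\rho)^2,\rho^2\big),\qquad \lambda(a,b)=\frac a{1-\rho}+\frac b\rho,\qquad h_t=\Big(\frac tJ\Big)^{1/3},\qquad w_t=\frac{2J^{4/3}t^{2/3}}v .$$

The linear function $\lambda$ is tangent to $g$ along the characteristic direction $\mathbf e$, and $\lambda(1,1)=\mu$.

**(F4)** ([13].) Write $p=\theta t\,\mathbf e-uw_t(1,1)$ and $p'=\theta't\,\mathbf e-u'w_t(1,1)$. As $t\to\infty$, the field $[L(p,p')-\lambda(p'-p)]/h_t$ converges in law, uniformly on compact subsets of $\{\theta<\theta'\}$, to a continuous random function, the directed landscape. For $\theta=0$, $\theta'=1$, $u'=0$, the limit has the law of $u\mapsto\mathcal A(u)-u^2$.

By continuity of the limit, moving either endpoint by $o(t)\,\mathbf e$ changes the rescaled field by a quantity that tends to zero in probability, locally uniformly in $u$.

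## Steady current in finite systems

We first show that the defect forgets its past exponentially fast.

By (3), we can fix $\delta>0$ and $K$ with $\mathbb EG(\mathbf0,\mathbf K)>(4+2\delta)K$. For $m<n$, let $W(m,n)$ be the largest $\omega$-weight of a path from $\mathbf m$ to $\mathbf n$ with no diagonal vertex in between, again omitting the first vertex. Call the open interval $(m,n)$ *active* if $W(m,n)\ge G_K(\mathbf m,\mathbf n)$. These events are independent for disjoint intervals.

We have $W(m,n)\le L(\mathbf m,\mathbf n)+\omega(\mathbf n)$. On the other hand, $G_K(\mathbf m,\mathbf n)$ dominates a sum of $\lfloor(n-m)/K\rfloor$ independent copies of $G(\mathbf0,\mathbf K)$. Compare both with $(4+\delta)(n-m)$, using (F1) and Chernoff's bound. This gives, for some $\gamma>0$,

$$\mathbb P\big((m,n)\text{ is active}\big)\le Ce^{-2\gamma(n-m)}.\tag{4}$$

Call an integer $k$ a *cut point* if it lies in no active interval. For $M\ge K$, every excursion from the diagonal made by an optimal path for $G_M$ spans an active interval. Hence at a cut point

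$$G_M(\mathbf m,\mathbf n)=G_M(\mathbf m,\mathbf k)+G_M(\mathbf k,\mathbf n)\qquad\text{for all }m\le k\le n.\tag{5}$$

**Lemma 1.** *The probability that $\{1,\dots,d\}$ contains no cut point is at most $Ce^{-cd}$.*

*Proof.* By (4), almost surely only finitely many active intervals contain 0. Raising $\omega(\mathbf0)$ activates no further interval containing 0, and it deactivates $(m,n)\ni0$ once $\omega(\mathbf0)>W(m,n)$. Since $\omega(\mathbf0)$ is unbounded and independent of the other weights, $\pi:=\mathbb P(0\text{ is a cut point})>0$.

Call an interval short if its length is at most $R$, and long otherwise. The event that $k$ lies in no short active interval has probability at least $\pi$. These events are independent along each residue class modulo $2R+1$. By Hoeffding's inequality, at least $\pi d/2$ of the points $1,\dots,d$ have this property, except with exponentially small probability.

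If none of these points is a cut point, they are all covered by long active intervals. Choose a minimal subfamily with the same union. Taking every second interval splits it into two families of disjoint intervals, and one of them has total length at least $\pi d/4$. By (4) and independence, such a family exists with probability at most

$$e^{-\gamma\pi d/4}\prod_I\big(1+Ce^{-\gamma|I|}\big)\le\exp\Big(-\frac{\gamma\pi d}4+C\sum_{n>R}(d+n)e^{-\gamma n}\Big).$$

The product runs over the long intervals that meet $[1,d]$. A large fixed $R$ finishes the proof. ∎

Now let $K\le M\le\infty$. Put $X_n^0=0$ and, for $d\ge1$,

$$X_n^d=G_M(\mathbf n-\mathbf d,\mathbf n)-G_M(\mathbf n-\mathbf d,\mathbf n-\mathbf1),\qquad Z_n^d=X_n^d-X_n^{d-1}.$$

These variables depend only on the weights in the square $[n-d,n]^2$ without its lower left corner. For $d\le M$ they do not depend on $M$.

Let $n-d_n$ be the last cut point below $n$. By (5), $X_n^d$ takes a constant value $X_n$ for all $d\ge d_n$. For every $d$, it lies between 0 and the sum of the weights in $[n-d_n,n]^2$. By Lemma 1 this sum has all moments, and Hölder's inequality gives

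$$X_n=\sum_{d\ge1}Z_n^d,\qquad \|Z_n^d\|_\kappa\le C_\kappa e^{-c_\kappa d}\quad(2\le\kappa<\infty).\tag{6}$$

The sequence $X_n$ is stationary and ergodic, and $X_n$ depends only on the weights in $(-\infty,n]^2$. Define

$$\mu_M=\mathbb EX_0=\sum_d\mathbb EZ_0^d,\qquad s_M^2=\sum_{d,d'}\ \sum_{|n|\le d+d'}\operatorname{Cov}(Z_0^d,Z_n^{d'}),\tag{7}$$

and put $s=s_\infty$. Let $S_k=X_0+X_{-1}+\dots+X_{-k+1}$ and $\bar S_k=S_k-k\mu_M$.

For fixed $d$, the variables $Z_n^d$ are i.i.d. along each residue class modulo $d$. Apply the inequalities of Doob and Marcinkiewicz–Zygmund to each class and sum over $d$. This yields

$$\Big\|\max_{|k-k'|\le n}|\bar S_k-\bar S_{k'}|\Big\|_\kappa\le C_\kappa\sqrt n\qquad\text{for each fixed }k'.\tag{8}$$

In this estimate the terms with $d>d_0$ contribute only $O(e^{-cd_0}\sqrt n)$. The remaining terms form a finitely dependent sequence, the same for all $M\ge d_0$, to which Donsker's theorem applies. Hence the increments of $\bar S$ on scale $n$, divided by $\sqrt n$, converge to Brownian motion. The variance per unit time is $s_M^2$ if $M$ is fixed, and $s^2$ if $M\to\infty$ together with $n$.

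*Proof of (a).* We have $G_M(\mathbf0,\mathbf n)=\sum_{i=1}^nX_i^i$, and $X_i^i=X_i$ for all large $i$. So the crossing times of the slow bond obey a law of large numbers with mean $\mu_M$ and a central limit theorem with variance $s_M^2$. Inverting these gives the corresponding statements for $Q(\tau)$. For finite $M$, $Q$ is an additive functional of a finite irreducible Markov chain, so its limiting variance is $D(r,N)$. Thus

$$j(r,N)=1/\mu_M,\qquad D(r,N)=s_M^2/\mu_M^3 .$$

Since $G_M\le G$, and since the terms of (7) with $d,d'\le M$ do not depend on $M$, eq. (6) gives

$$0\le\mu-\mu_M\le Ce^{-cM},\qquad s_M\to s.\tag{9}$$

This proves (a) and shows that

$$\sigma^2=s^2J^2/v.\tag{10}$$

∎

## Effects of the defect at large distances: residence times

Let $M\ge\max(x,K)$ and $q=(x,0)$, and define

$$T_x=\max_{k\ge0}\big[L_M(-\mathbf k,q)-S_k\big].\tag{11}$$

This is the stationary version of the time a particle spends on the sites $1,\dots,x$.

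**Lemma 2.** $\displaystyle\sum_{y=1}^x\langle\eta_y\rangle=j(r,N)\,\mathbb ET_x$.

*Proof.* Split a path at its last diagonal vertex and use $\omega\ge\xi$. The residence time of particle $n$ is then

$$G_M(\mathbf0,\mathbf n+q)-G_M(\mathbf0,\mathbf n)=\max_{0\le k\le n}\Big[L_M(\mathbf n-\mathbf k,\mathbf n+q)-\sum_{i=n-k+1}^nX_i^i\Big].$$

We have $\mu_M>4+2\delta$ and $g(x+k,k)\le4k+2x$. By (F1) and (8), the $k$-th bracket in (11) exceeds $-\delta k$ with probability $O(k^{-3})$, for fixed $x$.

Now $\sum_i|X_i^i-X_i|$ is almost surely finite and the term $k=0$ is nonnegative. By the Borel–Cantelli lemma, for all large $n$ the terms with $k>n/2$ contribute neither to the last display nor to the translate of (11) by $\mathbf n$. The other terms agree. So the residence times eventually coincide with the translates of $T_x$, and their average converges to $\mathbb ET_x$.

The time integral of $\sum_{y=1}^x\eta_y$ is the sum of the completed residence times, up to at most $x$ unfinished ones. Dividing by the elapsed time gives the claim, which is Little's law. ∎

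*Proof of (b).* Let $x\to\infty$ with any $M=M(x)\ge x$. Put $t=x/v$ and $k_*=\lfloor\rho^2t\rfloor$, so that $q-t\mathbf e=-\mathbf k_*+O(1)$. Define

$$Y_k=L_M(-\mathbf k,q)-\lambda(q+\mathbf k)-(\bar S_k-\bar S_{k_*})+(\mu-\mu_M)k .$$

Since $\lambda(q+\mathbf k)=x/(1-\rho)+\mu k$, we have the exact decomposition

$$T_x=\frac x{1-\rho}-\bar S_{k_*}+\max_{k\ge0}Y_k.\tag{12}$$

The term $\bar S_{k_*}$ fluctuates on the scale $\sqrt x$, but its mean is zero. We show in three steps that

$$\mathbb E\max_kY_k=\big(\Phi(\sigma)+o(1)\big)h_t.\tag{13}$$

*Step 1: upper bound and location of the maximum.* A direct computation gives

$$\lambda(q+\mathbf k)-g(q+\mathbf k)=\frac{v^2(k-\rho^2t)^2}{J\big(\rho\sqrt{x+k}+(1-\rho)\sqrt k\big)^2}\ge\frac{v^2(k-\rho^2t)^2}{J(x+k)} .$$

Together with (9) and $L_M\le L$, this implies for large $x$ and all $k\ge0$ that

$$Y_k\le C-c\,\frac{(k-k_*)^2}{x+k}+U_k,$$

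where

$$U_k=\big[L(-\mathbf k,q)-g(q+\mathbf k)\big]_++|\bar S_k-\bar S_{k_*}| .$$

We use the inequality $\mathbb E(U-z)_+^2\le z^{2-\kappa}\,\mathbb EU^\kappa$ in two ranges.

If $|k-k_*|\ge x^{4/5}$, the quadratic term is at least $c(x+k)^{3/5}$. By (F1) and (8), $\|U_k\|_\kappa\le C_\kappa(x+k)^{1/2}$. Taking $\kappa=40$ gives

$$\mathbb E\big(Y_k+c(x+k)^{3/5}\big)_+^2\le C(x+k)^{-14/5}.$$

The sum of these bounds over $k$ tends to zero.

Cover the remaining range by the sets $I_i=\{k:\ i\le|k-k_*|/x^{2/3}<i+1\}$ with $0\le i\le x^{2/15}$. On $I_i$ the quadratic term is at least $ci^2x^{1/3}$. By (F2) and (8), $\|\max_{I_i}U_k\|_8\le C(1+i)^{1/2}x^{1/3}$. Hence

$$\mathbb E\Big(x^{-1/3}\max_{I_i}Y_k+ci^2\Big)_+^2\le C(1+i)^{-8}.$$

Summing these estimates gives $\mathbb E(\max_kY_k)_+^2\le Cx^{2/3}$. It also gives, for every integer $R\ge1$,

$$\limsup_{x\to\infty}\ \mathbb E\Big(x^{-1/3}\max_{|k-k_*|\ge Rx^{2/3}}Y_k+cR^2\Big)_+^2\le CR^{-7}.\tag{14}$$

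*Step 2: removing the ends of the chain.* The point $q$ may lie on the edge of the strip, so we approach it along a geometric sequence. Let $\zeta=(1-\rho)/\rho$ and $q_i=q-\lfloor\zeta^i\mathbf e\rfloor$. Choose $I$ so that $\zeta^I$ is of order $x^{9/10}$.

On the rectangle with corners $q_{i+1}$ and $q_i$ we have $a-b\le x+1-(1-\rho)v\zeta^i$. This rectangle therefore lies in the strip for $i_0\le i<I$, where $i_0$ depends only on $r$. Concatenate the optimal paths in these rectangles, and join $q_{i_0}$ to $q$ by any path in the strip. We obtain

$$L_M(q_I,q)\ge\lambda(q-q_I)-V,\qquad V=C+\sum_{i=i_0}^{I-1}\big|L(q_{i+1},q_i)-\lambda(q_i-q_{i+1})\big| .$$

By (F1), $\|V\|_2\le C\sum_{i<I}\zeta^{i/3}\le Cx^{3/10}=o(x^{1/3})$.

Fix $R$ and consider the window $|k-k_*|\le Rx^{2/3}$. The segments from $-\mathbf k$ to $q_I$ stay at distance at least $cx^{9/10}$ from both edges of the strip. By (F3), all the corresponding optimal paths stay inside the strip, except on an event of probability at most $Cx\exp(-cx^{1/5})$. Outside that event, throughout the window,

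$$L(-\mathbf k,q_I)-\lambda(q_I+\mathbf k)-V\ \le\ L_M(-\mathbf k,q)-\lambda(q+\mathbf k)\ \le\ L(-\mathbf k,q)-\lambda(q+\mathbf k).\tag{15}$$

By (F4), the two outer expressions differ by $o(h_t)$ in probability, uniformly in the window.

We also apply the left inequality at $k=k_*$, together with (F1). On the exceptional event we use $Y_{k_*}\ge-Cx$. This gives $\mathbb E(Y_{k_*})_-^2\le Cx^{2/3}$. With Step 1, it follows that $\max_kY_k/h_t$ is bounded in $L^2$.

*Step 3: the limit.* Write $k=k_*+uw_t$ in the window. By (15) and (F4),

$$\frac{L_M(-\mathbf k,q)-\lambda(q+\mathbf k)}{h_t}\ \Rightarrow\ \mathcal A(u)-u^2 .$$

By (10) we have $s^2w_t/h_t^2=2\sigma^2$. The invariance principle for $\bar S$ therefore gives

$$-\frac{\bar S_k-\bar S_{k_*}}{h_t}\ \Rightarrow\ \sqrt2\,\sigma B(u).$$

Both limits hold in the uniform topology. The term $(\mu-\mu_M)k$ tends to zero by (9).

The two limits are independent. Indeed, the increments of $\bar S$ in the window depend only on the rows $b\le-k_*+Rx^{2/3}+1$. Replace $L_M$ by $L$, and move each starting point from $-\mathbf k$ to $-\mathbf k+\lfloor x^{3/4}\mathbf e\rfloor$. By (15) and (F4), this changes the first process by $o(1)$ in probability. For large $x$, the modified process uses only higher rows, so it is independent of the second process.

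The maximum of $Y_k/h_t$ over the window thus converges in law to the maximum in (1) over the corresponding interval. Letting $R\to\infty$ and using (14) removes the restriction to the window. The $L^2$ bound then gives convergence of the means, which is (13).

Finally, Lemma 2 and eqs. (9), (12) and (13) give

$$\sum_{y=1}^x\langle\eta_y\rangle=\frac{Jx}{1-\rho}+\big(\Phi(\sigma)+o(1)\big)Jh_t .$$

Since $J/(1-\rho)=\rho$ and $Jh_t=J^{2/3}v^{-1/3}x^{1/3}$, this is (2). The sequence $M(x)\ge x$ was arbitrary, so the convergence is uniform. ∎

## Sign of the amplitude

We prove (c) in three steps.

*The function $\Phi$.* For $\sigma=1$ the maximum in (1) has the Baik–Rains distribution [10], whose mean is zero [14]. So $\Phi(1)=0$.

Let $u_0$ maximize $\mathcal A(u)-u^2$. Evaluating the bracket in (1) at $u_0$ and averaging over $B$ gives $\Phi(1)\ge\Phi(0)$. The inequality is strict, because $B(u_0+1)-B(u_0)$ is unbounded, so that $u_0$ fails to be optimal with positive probability.

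Thus $\Phi(0)<0=\Phi(1)$. As $\Phi$ is convex, $\Phi(\sigma)$ has the sign of $\sigma-1$ for all $\sigma\ge0$.

*A bound on the diffusion constant.* Let $N$ be finite and write $j=j(r,N)$. For a configuration $\eta$, let $c_y(\eta)$ be the indicator that a jump across bond $y$ is possible, and let $\eta^y$ be the result of that jump. Define

$$f(\eta)=\lim_{\tau\to\infty}\big[\mathbb E_\eta Q(\tau)-j\tau\big],\qquad \Delta_y(\eta)=f(\eta^y)-f(\eta)+\mathbf 1_{\{y=0\}} .$$

Then $Q(\tau)+f(\eta(\tau))-j\tau$ is a martingale with jumps $\Delta_y$. Consequently

$$\sum_yr_yc_y\Delta_y=j\quad\text{for every }\eta,\qquad\qquad D(r,N)=\Big\langle\sum_yr_yc_y\Delta_y^2\Big\rangle.\tag{16}$$

Run two copies of the process with the same clocks, one of which has already made the extra jump across bond $y$. Counting that jump, the number of crossings of any bond in this copy never falls below the number in the other. Hence $\Delta_y\ge0$.

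The first identity in (16) now gives $\Delta_y\le j/r_y$ whenever $c_y=1$. So the sum in the second identity is at most $j^2/r$ when $c_0=1$, and at most $j^2$ when $c_0=0$. Using $\langle c_0\rangle=j/r$ and letting $N\to\infty$, we obtain

$$\frac DJ\le J+\frac{1-r}{r^2}\,J^2.\tag{17}$$

For $N=2$, the mean time between crossings of the slow bond is $1/r+3/2$. Hence $J\le2r/(2+3r)$, as noted in [2]. Inserting this into (17) and into $v$ gives, for $r<2/5$,

$$\sigma^2\le\frac{4+6r^2}{(2+3r)^{3/2}(2-5r)^{1/2}} .$$

The right side is below 1 exactly when $120r+216r^2+171r^3<32$. This holds for all $r\le0.19$.

*Continuation to weak defects.* Take $M=\infty$ and fix $r_*\in(0,1)$. As functions of the weights $\omega$, the variables $Z_n^d$ do not depend on $r$. If $F\in L^2$ involves only $\ell$ diagonal weights $\omega_1,\dots,\omega_\ell$, its expectation at defect rate $z$ is

$$\mathbb E_zF=\mathbb E_{r_*}\Big[F\prod_{i=1}^\ell\frac z{r_*}\,e^{(r_*-z)\omega_i}\Big].$$

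This expression is holomorphic in $z$ near $r_*$.

The squared modulus of each factor has mean $|z|^2/[r_*(2\operatorname{Re}z-r_*)]$, which tends to 1 as $z\to r_*$. By the Cauchy–Schwarz inequality, for each $\varepsilon>0$ there is a complex neighbourhood of $r_*$, independent of $F$ and $\ell$, on which $|\mathbb E_zF|\le e^{\varepsilon\ell}\|F\|_2$.

The terms of the two series in (7) involve at most $d$ and $d+d'$ diagonal weights, respectively. By (6), both series converge uniformly on such a neighbourhood once $\varepsilon$ is small. So $\mu$ and $s^2$ are real analytic on $(0,1)$. By (3) and (10), so is $\sigma^2$.

Since $\sigma^2-1$ is negative on $(0,0.19]$, its zeros have no accumulation point in $[0,1)$. This proves (c). ∎

## Conclusion

We have determined the long-range effect of a slow bond on the density profile. The accumulated deviation from the bulk density is $(A+o(1))x^{1/3}$, all the way to the end of an open chain. The amplitude is fixed by $J$ and $D$, so eq. (2) can be tested without a fitting parameter. The finite-size correction to the current is exponentially small for every $r<1$, in contrast with the $1/N$ correction of the homogeneous chain used in [4].

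The fluctuations of order $\sqrt x$ that underlie the argument of [3] appear in (12), but they average to zero. What survives is a bias of order $x^{1/3}$, analogous to the finite-time correction to the growth velocity found by Krug and Meakin [15]. Heuristically, this regime needs $w_t\ll k_*$, that is $x\gg(\rho v)^{-2}$. This length is large for both strong and weak defects, which may explain the exponents seen in simulations.

Three points remain open. Eq. (2) controls sums of densities, and we have not proved the asymptotics at a single site. We expect $\sigma<1$ for every $r<1$, but above $r=0.19$ we have shown only that $\sigma\ne1$ outside a discrete set. Finally, we have not treated other boundary rates or the ring, which were the settings of [3] and [1].
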